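# Bernstein–von Mises theorems for Dirichlet process mixtures

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove Bernstein–von Mises theorems for the mixture distribution, and for smooth functionals of the mixing distribution, under Dirichlet process mixture priors. The main examples are normal location mixtures with a random bandwidth, and deconvolution with ordinary smooth noise of any order $\beta>1/2$. In both, the rescaled posterior of the distribution function converges in $L^1(\mathbb R)$ to a Brownian bridge. The posterior therefore contracts at rate $n^{-1/2}$ in Wasserstein distance, which answers a question of Rousseau and Scricciolo, and Wasserstein credible balls have exact asymptotic coverage. We also prove a theorem for general kernels, treat Gaussian noise, and show that the plain Dirichlet process attains the minimax Wasserstein deconvolution rate up to logarithmic factors.

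## 1. Introduction

A Dirichlet process mixture models i.i.d. data $Y_1,\dots,Y_n$ by the density
$$p_G=\int_{\mathcal X}k_x\,dG(x),\qquad G\sim\mathrm{DP}(\alpha).$$
Are its credible intervals for functionals of $p_G$ or $G$ valid confidence intervals? This is the content of a Bernstein–von Mises (BvM) theorem.

### 1.1 Previous results

**BvM theorems** are known for the Dirichlet process with direct observations [16, 17]. They are also known for densities with exponential-family, Gaussian-process or histogram priors [3, 4, 18, 19]. For Dirichlet mixtures, the theorems of [6, 8] concern a Euclidean parameter, and $G$ is a nuisance. To our knowledge there is no BvM theorem for linear functionals of $p_G$ or $G$ in an infinite-dimensional Dirichlet mixture.

**Contraction rates for $p_G$** in Hellinger distance are well understood [11, 14, 23]. The Wasserstein rates of [5, 20] are no faster than the prior concentration rate, which is polynomially slower than $n^{-1/2}$ for densities of finite smoothness.

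**In deconvolution** with noise of order $\beta>1/2$, the minimax $W_1$ rate for $G$ is $n^{-1/(2\beta+1)}$ [7]. Rousseau and Scricciolo [20, 21] attain it up to logarithms for Laplace and Linnik noise, using a Gaussian-smoothed prior. For the plain Dirichlet process with Laplace noise, the bounds $n^{-1/8}$ of [9] and $n^{-3/16}$ of [20] miss the minimax rate $n^{-1/5}$.

The paper [20] leaves open whether that gap is real, and does not reach the minimax rate for $\beta<1$. It ends by asking for an $n^{-1/2}$ Wasserstein rate in nonparametric mixture models, and names BvM theorems as a further goal.

### 1.2 Results

The data are i.i.d. from $P_0$, with distribution function $F_0$. We write $Qf=\int f\,dQ$. The empirical measure and distribution function are $\mathbb P_n$ and $\mathbb F_n$, and $\|\cdot\|_n$ is the $L^2(\mathbb P_n)$ norm. The prior is $\Pi$, and the posterior is $\Pi_n$, with expectation $E_n$. A posterior draw of the mixture has law $P$ and distribution function $F$. Put
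$$\Delta=\sqrt n\,(P-\mathbb P_n).$$

We write $Z_n\rightsquigarrow Z$ if the bounded-Lipschitz distance $d_{BL}$ between the posterior law of $Z_n$ and the law of $Z$ tends to zero in probability. The letters $c,C$ denote positive constants and **$L$ denotes a power of $\log n$**. All three may change between occurrences, and $n$ is large. The $N(0,\sigma^2)$ density is $\phi_\sigma$.

Our main conclusion is, with $\mathbb B$ a Brownian bridge,
$$\sqrt n\,(F-\mathbb F_n)\rightsquigarrow\mathbb B\circ F_0\quad\text{in }L^1(\mathbb R).\tag{BvM}$$
If $\int\sqrt{F_0(1-F_0)}<\infty$, then $\sqrt n(\mathbb F_n-F_0)$ has the same limit [2]. Since $W_1$ is the $L^1$ distance between distribution functions, (BvM) then gives:

- $\Pi_n(W_1(P,P_0)>M_n/\sqrt n)\to0$ in probability, for every $M_n\to\infty$;
- $\Delta g\rightsquigarrow N(0,\operatorname{Var}_{P_0}g)$ for every Lipschitz $g$;
- exact asymptotic coverage of $W_1$ credible balls centred at $\mathbb P_n$, if $P_0$ is nondegenerate.

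Call a law *light-tailed* if it gives mass at most $Ce^{-r^c}$ to $\{|y|>r\}$. In Theorems 1 and 3, $\alpha$ has a density on $\mathbb R$ satisfying
$$c\,e^{-|x|^C}\le\alpha'(x)\le Ce^{-|x|^c}.\tag{1.1}$$

**Theorem 1 (mixtures of normals).** Let $P=G*N(0,\sigma^2)$, where $\sigma$ is a priori independent of $G$. Suppose its prior density is at least $c\exp(-C\sigma^{-\gamma})$ on $(0,1]$, for some $\gamma\in[1,2)$. Let $P_0$ be any light-tailed law.

(a) $\Pi_n(W_1(P,P_0)\le Ln^{-1/2})\to1$ in probability.

(b) If the prior is conditioned on $\sigma\le s_n=(\log n)^{-\nu}$, with $\nu$ a large enough constant, then (BvM) holds.

(c) (BvM) holds for the unconditioned prior if, for every $\eta>0$ and all large $r$,
$$\sup_{t\ge r}|\hat P_0(t)|/t\ge\exp(-r^\eta).\tag{1.2}$$

An inverse-gamma prior on $\sigma$ has $\gamma=1$. The law $P_0$ need not have a density. Condition (1.2) holds if $|\hat P_0(t)|\ge t^{-C}$ at one point of each interval $[r,r^2]$, for large $r$. Examples are the discrete, uniform, beta, gamma and Laplace laws.

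Next let $k_x$ be any measurable family of densities indexed by $\mathcal X\subset\mathbb R^d$, and let the true density be $p_0=p_{G_0}>0$. Define
$$A_Gb(y)=\frac{\int b(x)k_x(y)\,dG(x)}{p_G(y)},\qquad A_0=A_{G_0},\qquad\kappa_x=\frac{k_x}{p_0}.$$
Fix $\beta>1/2$ and put $\epsilon_n=n^{-\beta/(2\beta+1)}$. In the following conditions, statements about the data are to hold with probability tending to one, and $d_H$ is the Hellinger distance.

- **(A1)** $G_0\ll\alpha$, and $G_0(dG_0/d\alpha>e^r)\le Ce^{-r^c}$ for $r>0$.
- **(A2)** For every $m\ge0$, some subspace $U_m\subset L^2(\mathbb P_n)$ of dimension at most $m$ satisfies $\int\operatorname{dist}(\kappa_x,U_m)^2dG_0(x)\le L(1+m)^{1-2\beta}$.
- **(A3)** $\int\prod_i(p_G/p_0)(Y_i)\,d\Pi\ge e^{-Ln\epsilon_n^2}$, and $\Pi_n(d_H(p_G,p_0)>L\epsilon_n)\le n^{-2}$.
- **(A4)** $\|k_x-k_{x'}\|_1\le C|x-x'|^c$, and $\Pi_n(d_{BL}(G,G_0)>n^{-c})\le n^{-2}$.

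Conditions (A3) and (A4) are the usual outputs of contraction theory. Condition (A2) holds if the information operator $A_0^*A_0$ has eigenvalues $O(j^{-2\beta})$: use the leading singular functions and Markov's inequality at $m=0$ and at dyadic $m\le n$.

**Theorem 2 (general kernels).** Assume (A1)–(A4). Let $g=\sum_{j\ge0}A_0q_j$, where for some $s>1/2$ and $B<\infty$,
$$\|q_j\|_\infty\le B2^{j(\beta-s)},\qquad\|A_0q_j\|_\infty\le B2^{-js}.\tag{1.3}$$
Then $\Delta g\rightsquigarrow N(0,\operatorname{Var}_{P_0}g)$. In particular this holds for $g=A_0q$ with $q$ bounded and measurable.

The centring $\mathbb P_ng$ is efficient, because $g-P_0g$ lies in the closed tangent space.

For deconvolution let $k_x=k(\cdot-x)$. Assume that $k$ has an exponential moment of order greater than some $c_0>0$, and that for some $\beta>1/2$,
$$|\hat k(z)|\asymp(1+|z|)^{-\beta},\qquad|\hat k'(z)|\le C(1+|z|)^{-\beta-1}\qquad(|\operatorname{Im}z|\le c_0).\tag{1.4}$$
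Examples are Laplace noise, gamma noise of any shape $\beta>1/2$, and convolutions of these.

**Theorem 3 (ordinary smooth deconvolution).** Assume (1.4). Let $G_0$ have a measurable density $f_0\asymp w$, where $\log w$ is $c_0$-Lipschitz and $w(x)\le Ce^{-|x|^c}$.

(a) (BvM) holds.

(b) $\Pi_n(W_1(G,G_0)\le Ln^{-1/(2\beta+1)})\to1$ in probability.

(c) Let $\psi$ belong to the bounded Hölder class $C^r$, with $r>\beta+1/2$. Then $\psi(x)=\int g\,k_x$ for a bounded $g$, and
$$\sqrt n\,(G\psi-\mathbb P_ng)\rightsquigarrow N(0,\operatorname{Var}_{P_0}g).$$

(d) For standard Laplace noise, (b) holds for *every* light-tailed $G_0$, with rate $Ln^{-1/5}$. Also, (c) holds whenever $f_0\le Ce^{-|x|}$ and $\psi$ has compact support in an open set on which $\inf f_0>0$.

**Theorem 4 (Gaussian deconvolution).** Let $k=\phi_1$, let $\mathcal X$ be a compact interval, and let $\alpha$ have a density bounded away from zero on $\mathcal X$. Suppose that $G_0$, a law on $\mathcal X$, dominates a positive multiple of Lebesgue measure on some interval. Then the limit in Theorem 3(c) holds for every polynomial $\psi$, with $g$ the polynomial solving $g*\phi_1=\psi$.

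**Scope.** We do not treat $\beta\le1/2$, noise without exponential moments, or the Gaussian-smoothed deconvolution prior of [20]. Theorem 3(a) needs signal tails heavier than the noise tails. Very smooth laws, such as the normal, are covered by Theorem 1(a) and (b) but not by (c).

**Method.** Reweighting $G$ by a fixed function changes the prior by an explicit factor. This yields a Gaussian limit for $\Delta(A_Gb)$. The main task is to replace the random function $A_Gb$ by a fixed one. We do so by showing that the likelihood of a posterior draw cannot be improved much, either by shrinking the bandwidth (Section 3) or by adding a few atoms (Section 4).

## 2. Tools

Put $a=\alpha(\mathcal X)$ and $\bar\alpha=\alpha/a$. We work on data events $\Omega_n$ with $P_0^n(\Omega_n)\to1$, which do not depend on the test functions in the lemmas. Put $\mathbf P(\cdot)=E_0[1_{\Omega_n}\Pi_n(\cdot)]$, with integral $\mathbf E$. A statement holds **w.h.p.** if it fails with $\mathbf P$-measure at most $Ln^{-2}$. The symbol $o_P$ refers to the joint law of the data and a posterior draw.

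### 2.1 Two invariances

Let $\theta$ be a function bounded away from $0$ and $\infty$, and put $G^\theta=\theta G/G\theta$. Under the prior,
$$E\big[\Phi(G^\theta)\,e^{\alpha(\log\theta)}(G\theta)^{-a}\big]=E\,\Phi(G).\tag{2.1}$$
This is the quasi-invariance of the gamma process [24]. To check it, let $\mu=SG$ with $S\sim\Gamma(a,1)$ independent of $G$. The Laplace functional $Ee^{-\mu f}=e^{-\alpha(\log(1+f))}$ shows that, after weighting by $e^{\alpha(\log\theta)-\mu(\theta-1)}$, the measure $\theta\mu$ has the law of $\mu$. Integrating out $S$ gives (2.1).

By stick-breaking [22], $G=\sum_j\pi_j\delta_{x_j}$, where $\pi_j=\eta_j\prod_{i<j}(1-\eta_i)$, and $\eta_j\sim\mathrm{Beta}(1,a)$ and $x_j\sim\bar\alpha$ are all independent. If $\tilde G\sim\mathrm{DP}(\alpha)$ is independent of these, then
$$\sum_{j\le m}\pi_j\delta_{x_j}+\Big(1-\sum_{j\le m}\pi_j\Big)\tilde G\sim\mathrm{DP}(\alpha).\tag{2.2}$$
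For any subprobability vector $\pi^*$ and $\zeta\in(0,1)$, confining each $\eta_j$ to within $\zeta/m^2$ of its target value gives
$$\Pi\Big(\sum_{j\le m}|\pi_j-\pi_j^*|\le\zeta\Big)\ge(c\zeta/m^2)^{m(a\vee1)}.\tag{2.3}$$

### 2.2 A Stein identity

Define a probability measure $\bar G$ by $\bar Gb=\mathbb P_nA_Gb$. Since $PA_Gb=Gb$,
$$T(b):=\Delta(A_Gb)=\sqrt n\,(G-\bar G)b.$$
Stein's method was recently applied to semiparametric BvM problems, for finite-dimensional priors, in [19].

**Lemma 5.** We have $E_nG=(\alpha+nE_n\bar G)/(a+n)$. For nonrandom $b$ with $|b|\le B$,
$$(E_nT(b)^2)^{1/2}\le(E_n\|A_Gb\|_n^2)^{1/2}+CB/\sqrt n.\tag{2.4}$$
Suppose $b_n$ is nonrandom, $\|b_n\|_\infty=o(n^{1/4})$, and $E_n\|A_Gb_n-g\|_n^2\to0$ in probability for some $g\in L^2(P_0)$. Then $T(b_n)\rightsquigarrow N(0,\operatorname{Var}_{P_0}g)$.

*Proof.* Write $G_s=G^{\exp(sb)}$. Applying (2.1) to $\Phi$ times the likelihood gives
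$$E_n\Big[\Phi(G_s)\,e^{s\alpha b}(Ge^{sb})^{-a-n}\prod_iA_G(e^{sb})(Y_i)\Big]=E_n\Phi(G).$$
At $s=0$, the derivatives of $G_sb$ and $A_{G_s}b$ are $Gb^2-(Gb)^2$ and $A_Gb^2-(A_Gb)^2$. Take $\Phi=\varphi(T)$ with $T=T(b)$ and $\varphi\in C^1$. For fixed $n$ everything is bounded, so we may differentiate at $s=0$:
$$E_n[T\varphi(T)]=E_n\Big[\varphi'(T)\Big(\|A_Gb\|_n^2-(Gb)^2+\frac{T(b^2)}{\sqrt n}\Big)\Big]+\frac{E_n[\varphi(T)(\alpha b-aGb)]}{\sqrt n}.\tag{2.5}$$

The choice $\varphi=1$ gives the formula for $E_nG$, and also $|E_nT(b^2)|\le aB^2/\sqrt n$. The choice $\varphi(T)=T$ then gives
$$E_nT^2\le E_n\|A_Gb\|_n^2+aB^2/n+2aB\,E_n|T|/\sqrt n,$$
which implies (2.4).

For the limit, (2.4) gives $E_n|T(b_n^2)|=o(\sqrt n)$. Also $Gb_n=\mathbb P_nA_Gb_n+T/\sqrt n$. Hence the factor multiplying $\varphi'$ in (2.5) tends to $v=\operatorname{Var}_{P_0}g$ in $L^1(\Pi_n)$, in probability. Taking $\varphi(T)=e^{iuT}$, the function $\chi_n(u)=E_ne^{iuT}$ satisfies $\chi_n'(u)+uv\chi_n(u)\to0$ locally uniformly, in probability. Thus $\chi_n(u)\to e^{-vu^2/2}$. ∎

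If the kernel has a hyperparameter $\sigma$, a priori independent of $G$, then (2.5) holds given $\sigma$ and hence after averaging over $\sigma$. So Lemma 5 and the next lemma remain valid.

Put $g_t=1_{(-\infty,t]}-F_0(t)$.

**Lemma 6.** Let $P_0$ be light-tailed and let $R$ be a positive power of $\log n$. For $|t|\le R$, let $b_{n,t}$ be nonrandom, jointly measurable and bounded by $n^{1/5}$. Put $e_n(t)=(E_n\|A_Gb_{n,t}-g_t\|_n^2)^{1/2}$. If $\int_{-R}^Re_n\to0$ in probability, then the process $Z_n(t)=T(b_{n,t})1_{|t|\le R}$ satisfies $Z_n\rightsquigarrow\mathbb B\circ F_0$ in $L^1(\mathbb R)$.

*Proof.* Let $\mathcal M$ average a function of $t$ over the cells of a fixed finite partition of a bounded interval, and set it to zero outside. By linearity of $T$, Lemma 5 and the Cramér–Wold device, $\mathcal MZ_n\rightsquigarrow\mathcal M(\mathbb B\circ F_0)$. By (2.4),
$$E_n\|Z_n-\mathcal MZ_n\|_1\le\int\|g_t-(\mathcal Mg)_t\|_n\,dt+2\int_{-R}^Re_n+o(1).$$
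The first integral has mean at most $\int\|g_t-(\mathcal Mg)_t\|_{L^2(P_0)}dt$. This quantity also bounds $E\|\mathbb B\circ F_0-\mathcal M(\mathbb B\circ F_0)\|_1$. It can be made arbitrarily small, because $t\mapsto g_t$ is Bochner integrable in $L^2(P_0)$. ∎

### 2.3 Tails and change of measure

**Lemma 7.** Assume (1.1) and $\max_i|Y_i|\le L$. Let $k_x=k(\cdot-x)$ with $k(u)\le Ce^{-c|u|}$ for $|u|\ge1$. Then $E_n[1/p_G(Y_i)]\le e^L$. Moreover, for every sufficiently large power $R$ of $\log n$, the measure $Q=E_n[G+\bar G+P]$ satisfies
$$Q(|x|>R)+\int_R^\infty Q(|x|>t)\,dt\le n^{-4}.$$
The bounds depend on $k$ only through $c$ and $C$.

*Proof.* Apply Lemma 5 to the sample $Y_{-i}$ without $Y_i$. It gives $E[G\mid Y_{-i}]\ge\alpha/(a+n)$. By Bayes' formula,
$$E_n\frac1{p_G(Y_i)}\le\frac1{E[p_G\mid Y_{-i}](Y_i)}\le\frac{a+n}{(k*\alpha)(Y_i)}\le e^L.$$
Hence $E_n\bar G(|x|>t)\le e^{L-ct}$ for $t\ge L$. The formula for $E_nG$, together with (1.1) and $P(|y|>t)\le G(|x|>t/2)+Ce^{-ct}$, gives the rest. ∎

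From now on $R$ is such a power, chosen larger than $\max_i|Y_i|$.

Call a function *admissible* if it depends measurably on $G$ but not on the data.

**Lemma 8.** Suppose the first bound in (A3) holds on $\Omega_n$ for some $\epsilon_n\ge n^{-1/2}$. If $f$ is admissible and $|f|\le B$, then w.h.p.
$$|(\mathbb P_n-P)f|\le L\epsilon_n\big((Pf^2)^{1/2}+B\epsilon_n\big),\qquad\|f\|_n\le2(Pf^2)^{1/2}+LB\epsilon_n.$$

*Proof.* For an event $D$ with sections $D_G$, Fubini's theorem gives $\mathbf P(D)\le e^{Ln\epsilon_n^2}\int P_G^n(D_G)\,d\Pi(G)$. Apply Bernstein's inequality under $P_G^n$ to $f$ and to $f^2$. ∎

Finally, for $h_j=2^{-j}h_0$ we have the telescoping identity
$$f=\phi_{h_0}*f+\sum_{j=1}^J\phi_{h_j}*(f-\phi_{\sqrt3h_j}*f)+(f-\phi_{h_J}*f).\tag{2.6}$$

## 3. Proof of Theorem 1

Write $\ell(p)=\sum_i\log p(Y_i)$, and let $p$ be the density of the posterior draw. Let $\bar s=1$ for the original prior and $\bar s=s_n$ for the conditioned one. Conditioning only increases the prior density on $(0,s_n]$, so no power $L$ below depends on $\nu$.

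**Step 1: a posterior draw nearly maximizes the likelihood.** We claim that w.h.p., for all $\tau\in[1/(2n),\bar s]$ and all probability measures $Q$,
$$\ell(p)\ge\ell(\phi_\tau*Q)-L\tau^{-\gamma}.\tag{3.1}$$

Projecting $Q$ onto $[-R,R]$ does not decrease the likelihood. Next mix in the uniform law on $[-R,R]$ with weight $1/n$. This loses at most a factor $4$ and makes the density at least $n^{-2}$ at the data.

Cut $[-R,R]$ into $\lceil2R/\tau\rceil$ equal intervals and put $J=\lceil\log n\rceil$. On each interval, Carathéodory's theorem replaces $Q$ by at most $J$ atoms with the same moments of order less than $J$. Since $\|\phi_1^{(J)}\|_\infty\le\sqrt{J!}$, the density changes by at most $2\tau^{-1}(J!)^{-1/2}\le n^{-4}$. There are at most $L/\tau$ atoms in total.

Perturbing these atoms, the weight vector and the bandwidth by $n^{-8}$ changes the density by at most $n^{-4}$ again. By (1.1) and (2.3), such perturbations have prior probability at least $e^{-L\tau^{-\gamma}}$. Thus the marginal likelihood $\mathcal Z$ satisfies $\log\mathcal Z\ge\ell(\phi_\tau*Q)-L\tau^{-\gamma}$. Since $\Pi_n(e^{\ell(p)}<n^{-2}\mathcal Z)\le n^{-2}$, the claim follows.

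**Step 2: the draw fits the data below its own bandwidth.** Let $1/n\le\tau\le\sigma\wedge1$, and let $f=\phi_\tau*u$ with $|u|\le1$. For $|t|\le1/2$ consider the density
$$\frac{p\,(1+tf)}{1+tPf}=\frac{(\phi_\sigma*G)\,\big(\phi_\tau*(1+tu)\big)}{1+tPf}.$$
A product of Gaussian kernels is a multiple of a Gaussian kernel. So this is exactly a normal location mixture with bandwidth $(\sigma^{-2}+\tau^{-2})^{-1/2}\ge\tau/2$, and it has the form $\phi_{\tau/2}*Q$.

By (3.1) and the inequalities $z-z^2\le\log(1+z)\le z$ for $z\ge-1/2$,
$$nt(\mathbb P_n-P)f-nt^2\le L\tau^{-\gamma}.$$
Optimizing over $t$ gives $|\Delta f|\le L\tau^{-\gamma/2}$. If the optimal $|t|$ exceeds $1/2$, this bound is trivial.

Now use (2.6) with $h_0=\tau$ and $h_J\in[1/n,2/n)$. W.h.p., simultaneously for all such $\tau$,
$$|\Delta f|\le L\tau^{1-\gamma/2}\quad\text{for all 1-Lipschitz $f$ with }|f|\le\tau.\tag{3.2}$$

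If $\sigma>1$, apply (3.2) with $\tau=1$ to a fixed compactly supported $f$ with $P_0f>3/4$. This gives $1/2\le Pf\le C/\sigma$. So we may condition on $\sigma\le C$, and Lemma 7 then applies uniformly given $\sigma$.

**Step 3: replacing $g$ by $A_Gg$.** Let $g$ be 1-Lipschitz and put $f=g-A_Gg$. Let $X\sim G$ and $Y=X+\sigma Z$, with $Z$ an independent standard normal. Then $f(y)=E[g(Y)-g(X)\mid Y=y]$, so $Pf^2\le\sigma^2$.

Put $\Lambda=-\log(\sqrt{2\pi}\sigma p)\ge0$. We have $E[e^{(X-y)^2/2\sigma^2}\mid Y=y]=e^{\Lambda(y)}$. As in [13], Jensen's inequality gives
$$E[(X-y)^2\mid Y=y]\le2\sigma^2\Lambda(y).\tag{3.3}$$
Also $(A_Gg)'=\sigma^{-2}\operatorname{Cov}(g(X),X\mid Y=y)$ and $\Lambda'=\sigma^{-2}E[y-X\mid Y=y]$. Therefore
$$|f|\le\sigma\sqrt{2\Lambda},\qquad|f'|\le1+2\Lambda,\qquad|\Lambda'|\le\sqrt{2\Lambda}/\sigma.$$

By Lemma 7, w.h.p. $\min_ip(Y_i)\ge e^{-L}$ and $P(|y|>R)\le n^{-2}$. If $\sigma<1/n$, then $P|f|+\mathbb P_n|f|\le L/n$.

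If $\sigma\ge1/n$, choose a power $L_0$ of $\log n$ so large that $\max_i\Lambda(Y_i)\le L_0$ and
$$P(\Lambda>L_0)\le2Rne^{-L_0}+n^{-2}\le2n^{-2}.$$
Let $\chi=\min\{1,(2-\Lambda/L_0)_+\}$. The function $f\chi$ is bounded by $2\sigma\sqrt{L_0}$ and is $(5+4L_0)$-Lipschitz, so (3.2) applies to a multiple of it. The function $f(1-\chi)$ vanishes at the data, and $P|f(1-\chi)|\le2\sigma/n$ by Cauchy–Schwarz.

Taking the supremum over $g$ and using Kantorovich duality, we obtain w.h.p.
$$\int\big|\sqrt n(F-\mathbb F_n)(t)-T(g_t)\big|\,dt=\sup_g|\Delta(g-A_Gg)|\le L(\sigma\vee n^{-1})^{1-\gamma/2}.\tag{3.4}$$

**Step 4: conclusion.** Lemma 7 gives $\int_{|t|>R}|T(g_t)|\,dt=o_P(1)$. By (2.4), $E_n\int_{-R}^R|T(g_t)|\,dt\le CR$. With (3.4) and $W_1(\mathbb P_n,P_0)=O_P(n^{-1/2})$, this proves (a).

For (b), the right side of (3.4) tends to zero if $\nu$ is large. By (3.3),
$$\int\|A_Gg_t-g_t\|_n^2\,dt\le\frac1n\sum_iE[|X-Y|\mid Y=Y_i]\le\sigma\,\mathbb P_n\sqrt{2\Lambda}.$$
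Lemma 7 and Jensen's inequality give $E_n[\Lambda(Y_i)\mid\sigma]\le L+\log(1/\sigma)$. So the posterior mean of the last display is at most $Ls_n$. Lemma 6 applies with $b_{n,t}=g_t$, since $\int_{-R}^Re_n\le(2RLs_n)^{1/2}\to0$. This proves (b).

For (c), use (1.2) to choose a nonrandom $t_n\ge s_n^{-1}\sqrt{2\log n}$ with $|\hat P_0(t_n)|/t_n\ge n^{-1/4}$. If $\sigma>s_n$, then $|\hat P(t_n)|\le1/n$. Applying (3.2) to $\cos(t_ny)/t_n$ and $\sin(t_ny)/t_n$ then gives $|\hat{\mathbb P}_n(t_n)|/t_n\le Ln^{-1/2}$. But $\hat{\mathbb P}_n(t_n)-\hat P_0(t_n)=O_P(n^{-1/2})$. Hence $\Pi_n(\sigma>s_n)\to0$ in probability, and (c) follows from (b). ∎

**Remark.** Theorem 1(c) fails for $\gamma=2$. Take $P_0=\delta_0$ and an inverse-gamma$(a_0,b_0)$ prior on $\sigma^2$. The marginal likelihood of $\sigma$ is $\sigma^{-n}$ times an increasing function. So the posterior of $\sigma^2$ stochastically dominates the inverse-gamma$(a_0+n/2,b_0)$ law. Then $W_1(P,\mathbb P_n)\ge\sigma\sqrt{2/\pi}\ge c/\sqrt n$ with posterior probability tending to one, whereas $\mathbb B\circ F_0=0$.

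## 4. Proof of Theorem 2

### 4.1 Sparse quadrature

The next two lemmas combine subsampling and recombination, as in [12], with a deterministic form of the rounding idea of [1].

**Lemma 9.** Let $v_1,\dots,v_N$ lie in a Hilbert space, and let $U$ be a subspace of dimension at most $m+1$, where $m\ge1$. Let $r_i$ be the component of $v_i$ orthogonal to $U$. Suppose $u\in[0,2/m]^N$ and $\sum u_i\le2$. Then some $\omega\in[0,2/m]^N$ with at most $8m$ nonzero coordinates satisfies
$$\sum\omega_i=\sum u_i,\qquad z:=\sum(\omega_i-u_i)v_i\perp U,\qquad\|z\|^2\le\frac4m\sum u_i\|r_i\|^2.$$

*Proof.* Consider the polytope of $\omega\in[0,2/m]^N$ that agree with $u$ on $\sum\omega_i$, on $\sum\omega_i\|r_i\|^2$ and on $\sum\omega_i(v_i-r_i)$. These are at most $m+3$ linear constraints. On this polytope maximize
$$\Phi(\omega)=2\sum\omega_i^2\|r_i\|^2-\Big\|\sum(\omega_i-u_i)r_i\Big\|^2.$$
Choose a maximizer for which $S=\{i:0<\omega_i<2/m\}$ is smallest.

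Suppose $|S|\ge2m+6$. The directions supported on $S$ that preserve the constraints form a space of dimension at least $|S|/2$. The Gram matrix of the vectors $r_i/\|r_i\|$, $i\in S$ (with $0/0=0$), has trace at most $|S|$. So fewer than $|S|/2$ of its eigenvalues exceed $2$. Hence one such direction $e\ne0$ satisfies $\|\sum e_ir_i\|^2\le2\sum e_i^2\|r_i\|^2$.

Along $e$, the function $\Phi$ is convex with an interior maximum, so it is constant. We can therefore move until a coordinate leaves $S$, a contradiction.

At most $m$ coordinates equal $2/m$, so at most $3m+5\le8m$ are nonzero. Finally $\Phi(\omega)\ge\Phi(u)\ge0$, which gives $\|z\|^2\le(4/m)\sum\omega_i\|r_i\|^2$. ∎

For a finite measure $\xi$, write $\kappa_\xi=\int\kappa_x\,d\xi$.

**Lemma 10.** Assume (A1), and fix data satisfying (A2). Let $1\le m\le2n\epsilon_n^2$, $|q|\le1$ and $|\rho|\le2$. With probability at least $e^{-Lm}$, independent points $x_1,\dots,x_{8m}\sim\bar\alpha$ carry a measure $\xi^*\ge0$ with the following property. Every measure $\xi$ on these points with $\|\xi-\xi^*\|_{TV}\le n^{-4}$ satisfies
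$$|\xi(\mathcal X)-1-G_0q|+|\mathbb P_n[\rho(\kappa_\xi-1-A_0q)]|\le\frac Cn,\qquad\|\kappa_\xi-1-A_0q\|_n\le Lm^{-\beta}.\tag{4.1}$$

*Proof.* Draw $N=n^4$ independent points $z_i\sim G_0$, and put $u_i=(1+q(z_i))/N$. By (A2), $\int\|\kappa_x\|_n^2dG_0\le L$. By (A1) and the Chebyshev and Markov inequalities, the following hold together with probability at least $1/2$:

- $|\sum u_i-1-G_0q|\le1/n$ and $\|\sum u_i\kappa_{z_i}-1-A_0q\|_n\le1/n$;
- $\sum u_i\operatorname{dist}(\kappa_{z_i},U_m)^2\le Lm^{1-2\beta}$;
- $\|\kappa_{z_i}\|_n\le n^3$ and $(dG_0/d\bar\alpha)(z_i)\le e^L$ for all $i$.

Apply Lemma 9 with $v_i=\kappa_{z_i}$ and $U=U_m+\operatorname{span}(\rho)$. It gives a measure $\xi^*$ on $8m$ of the points that satisfies (4.1). Since $\|\kappa_{z_i}\|_n\le n^3$, (4.1) survives the stated perturbations.

Take a union bound over the at most $N^{8m}$ subsets. The set of $8m$-tuples that have the required property, and have $dG_0/d\bar\alpha\le e^L$ at each point, has $G_0^{8m}$-measure at least $N^{-8m}/2$. Its $\bar\alpha^{8m}$-measure is therefore at least $e^{-Lm}$. ∎

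### 4.2 A modulus of continuity for the posterior

**Proposition 11.** Assume (A1)–(A3). Let $q$ be admissible and $b$ nonrandom, both bounded by $1$. Then w.h.p.
$$|\Delta(A_0q-A_Gb)|\le L\,\delta^{1-1/(2\beta)},\qquad\text{where }\delta=\|A_0q-A_Gb\|_n+\epsilon_n.$$

*Proof.* For $1\le m\le2n\epsilon_n^2$ put $t=t_m=c\,m^{\beta+1/2}/\sqrt n$, with $c$ so small that $t\le1/4$. Put $\theta=1-t(1+b)\in[1/2,1]$. With fresh stick-breaking variables, define
$$G'=\sum_{j\le8m}\pi_j\delta_{x_j}+\Big(1-\sum_{j\le8m}\pi_j\Big)G^\theta,\qquad I_m(G)=E_{\pi,x}\prod_i\frac{p_{G'}}{p_G}(Y_i).$$
The weight in (2.1) is at least $2^{-a}$. With (2.2), this shows that the prior law of $G'$ is at most $2^a\Pi$. Hence $E_nI_m\le2^a$, and w.h.p.
$$I_m(G)\le n^3\quad\text{for all }m.\tag{4.2}$$

Let $\rho=\min(p_0/p_G,2)$. Both $P(\rho-1)^2$ and $\int(p_0-2p_G)_+$ are at most $Cd_H^2(p_G,p_0)$. By (A3) and Lemma 8, w.h.p.
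$$\|\rho-1\|_n^2+\big|(\mathbb P_n-P)[(\rho-1)(1+A_0q)]\big|+\int(p_0-2p_G)_+\le L\epsilon_n^2.\tag{4.3}$$

Fix the data and a $G$ satisfying (4.2) and (4.3). Take $m=\lceil\delta^{-1/\beta}\rceil$, so that $t\asymp\delta^{-1-1/(2\beta)}n^{-1/2}$. We bound $I_m(G)$ from below. Write
$$G'=\frac{\theta G+t\xi}{G\theta+t\xi(\mathcal X)},\qquad\xi=\frac{G\theta}{t}\cdot\frac{\sum_{j\le8m}\pi_j\delta_{x_j}}{1-\sum_{j\le8m}\pi_j}.$$
For atoms as in Lemma 10, the weights $\pi^*$ that give $\xi=\xi^*$ sum to at most $3/5$. So all weights within $n^{-5}$ of $\pi^*$ give $\|\xi-\xi^*\|_{TV}\le n^{-4}$. By (2.3), the estimates (4.1) hold with $(\pi,x)$-probability at least $e^{-Lm}$.

On that event put $r=\rho\kappa_\xi-1-A_Gb\ge-2$. Since $p_\xi/p_G\ge\rho\kappa_\xi$,
$$\frac{p_{G'}}{p_G}\ge\frac{1+tr}{1+t(\xi(\mathcal X)-1-Gb)}.$$
Therefore
$$\sum_i\log\frac{p_{G'}}{p_G}(Y_i)\ge nt\big[\mathbb P_nr-\xi(\mathcal X)+1+Gb\big]-nt^2\|r\|_n^2.$$

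By (4.1) and (4.3),
$$\|r\|_n\le2\|\kappa_\xi-1-A_0q\|_n+2\|\rho-1\|_n+\|A_0q-A_Gb\|_n\le L\delta.$$
To evaluate the square bracket, use (4.1), $PA_Gb=Gb$ and $P_0A_0q=G_0q$. Up to $O(1/n)$, it equals
$$(\mathbb P_n-P)(A_0q-A_Gb)+(\mathbb P_n-P)[(\rho-1)(1+A_0q)]-\int(p_0-2p_G)_+(1+A_0q).$$
The last two terms are bounded by (4.3). Comparing with (4.2), we get
$$(\mathbb P_n-P)(A_0q-A_Gb)\le L\Big(t\delta^2+\frac m{nt}+\epsilon_n^2\Big).$$
Each of the three terms is at most $C\delta^{1-1/(2\beta)}n^{-1/2}$. For the last one, note that $\sqrt n\,\epsilon_n^2=\epsilon_n^{1-1/(2\beta)}$. Replacing $(q,b)$ by $(-q,-b)$ gives the opposite inequality. ∎

### 4.3 High and low frequencies

Choose $J_n$ with $2^{J_n}\asymp n^{1/(2\beta+1)}$. Then $\epsilon_n\asymp2^{-J_n\beta}$ and $\sqrt n\,\epsilon_n\asymp2^{J_n/2}$.

**Lemma 12.** Assume (A1)–(A3). If admissible functions $q_j$ satisfy (1.3) and $0\le J\le J_n$, then w.h.p.
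$$\Big|\Delta\sum_{j\ge J}A_0q_j\Big|\le BL\,2^{-J(s-1/2)}.$$

*Proof.* For $j\le J_n$, apply Proposition 11 to $q_j/(B2^{j(\beta-s)})$ and $b=0$. Here $\delta\le C2^{-j\beta}$, so $|\Delta A_0q_j|\le BL2^{-j(s-1/2)}$. The sum over $j>J_n$ is uniformly bounded by $CB2^{-J_ns}$. By Lemma 8 it contributes at most $BL2^{-J_n(s-1/2)}$. ∎

**Lemma 13.** Assume (A1)–(A4). There is $c>0$ such that, for every nonrandom bounded $q$, some nonrandom $b$ with $\|b\|_\infty\le\|q\|_\infty$ satisfies
$$(\mathbf E\|A_Gb-A_0q\|_n^2)^{1/2}+\mathbf E|\Delta(A_0q)-T(b)|\le n^{-c}\|q\|_\infty.$$

*Proof.* Assume $|q|\le1$. Let $c_1\le1$ be an exponent valid in both parts of (A4), and put $\zeta=n^{-c_1^2/2}$. Let $X\sim G_0$, and let $Z$ be $X$ plus independent $N(0,\zeta^2I)$ noise. Let $X'$ be a conditionally independent copy of $X$ given $Z$. Define
$$b(x)=E[q(X)\mid X'=x]=\int\phi_\zeta(z-x)\,E[q(X)\mid Z=z]\,dz.$$
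Then $|b|\le1$, the function $b$ is $(C/\zeta)$-Lipschitz, and
$$\Big\|\int(b-q)k_x\,dG_0\Big\|_1=\big\|E[q(X)(k_{X'}-k_X)]\big\|_1\le C\zeta^{c_1}.$$
Couple $G$ and $G_0$ optimally for the cost $|x-x'|\wedge1$. This gives
$$\Big\|\int bk_x\,d(G-G_0)\Big\|_1\le C\zeta^{-1}d_{BL}(G,G_0)^{c_1}.$$
Together with $\|p_G-p_0\|_1\le L\epsilon_n$, these bounds show that $P|A_Gb-A_0q|\le n^{-c}$ w.h.p. By Lemma 8, $\|A_Gb-A_0q\|_n\le n^{-c}$ w.h.p. Now apply Proposition 11. On the exceptional event the two quantities in the statement are at most $2$ and $4\sqrt n$, so that event contributes negligibly. ∎

*Proof of Theorem 2.* Take $2^J\asymp n^{c'}$ with $c'>0$ small. Put $q=\sum_{j<J}q_j$, so that $\|q\|_\infty\le C2^{J\beta}$. Lemmas 12 and 13 give nonrandom $b_n$ with
$$\|b_n\|_\infty=o(n^{1/4}),\qquad\Delta g=T(b_n)+o_P(1),\qquad\mathbf E\|A_Gb_n-g\|_n^2\to0.$$
Lemma 5 finishes the proof. ∎

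## 5. Proof of Theorem 3

### 5.1 Kernel estimates

For $h\in(0,1]$ define $K_h$ by $\hat K_h=\hat\phi_h/\hat k$, so that $k*K_h=\phi_h$. Put $s_0=1/4+(\beta\wedge1)/2>1/2$. We claim that
$$\int e^{c_0|u|}|K_h(u)|\,du\le Ch^{-\beta},\qquad\int e^{c_0|u|}|k(u\pm h)-k(u)|\,du\le Ch^{s_0}.\tag{5.1}$$
Use the Carlson–Beurling inequality $\|v\|_1^2\le C\|\hat v\|_2\|\hat v'\|_2$ on the lines $\operatorname{Im}z=\pm c_0$. By (1.4), the two $L^2$ norms are $O(h^{-\beta-1/2})$ and $O(h^{-\beta+1/2})$ for $K_h$. For the increment of $k$ they are $O(h^{(\beta\wedge1)-1/2})$ and $O(h)$. This gives (5.1).

Since $\hat k'$ is integrable on these lines, $k$ has a version that is continuous away from zero and satisfies $|u|k(u)\le Ce^{-c_0|u|}$. So Lemma 7 applies.

### 5.2 Verification of (A1)–(A4)

In this subsection we use only that $G_0$ is light-tailed, that $f_0$ is bounded, and that
$$f_0(x)\le Ce^{\lambda|x-y|}p_0(y)\quad\text{for all $x,y$, for some }\lambda<2c_0.\tag{5.2}$$
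If $f_0\asymp w$, then $p_0\asymp w$, and (5.2) holds with $\lambda=c_0$. For Laplace noise and $f_0\le Ce^{-|x|}$, we have $p_0(y)\ge ce^{-|y|}$, and (5.2) holds with $\lambda=1$ and $c_0=3/4$.

**(A1)** follows from (1.1).

**(A2).** Let $\chi$ be smooth, supported in $(-1,2)$, and equal to $1$ on $[0,1]$. Write
$$\chi(y)k(y-x)=e^{\pm c_0x}\cdot\chi(y)e^{\mp c_0y}\cdot e^{\pm c_0(y-x)}k(y-x).$$
By (1.4), its Fourier transform in $y$ is bounded by $Ce^{-c_0|x|}(1+|t|)^{-\beta}$. Truncate its Fourier series on $[-1,2]$ at order $N$, and translate by an integer $l$. This approximates $k_x$ on $[l,l+1]$ with squared $L^2$ error at most $Ce^{-2c_0|x-l|}N^{1-2\beta}$.

Do this on all unit intervals meeting $[-R,R]$, and divide by $p_0$. The approximants lie in a fixed space of dimension at most $CRN$. By (5.2), their squared empirical error on $[-R,R]$, integrated against $G_0$, has mean at most $CRN^{1-2\beta}$. For the zero approximant the bound is $CR$. Markov's inequality at dyadic $N\le n$ gives (A2).

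**(A3), first part.** Apply Lemma 10 with $q=0$, $\rho=1$ and $m=\lceil n\epsilon_n^2\rceil$ to the first $8m$ stick-breaking atoms. The density $k$ is bounded below on some interval. So we can confine the next $N_0\le CR$ atoms to intervals of fixed length in such a way that every $y\in[-R,R]$ has $k(y-x_j)\ge c$ for one of them.

Require the weight vector to be within $n^{-5}$ of the following target: $(1-1/n)\xi^*/\xi^*(\mathbb R)$ on the first group of atoms, and $1/(nN_0)$ on each atom of the second. All this has prior probability at least $e^{-Lm}$.

Let $\xi'$ be the part of $G$ on the first group, and put $z=\max(\kappa_{\xi'},n^{-2})$. Then $p_G/p_0\ge z$ at the data. By (4.1), $\mathbb P_nz\ge1-C/n$ and $\|z-1\|_n\le L\epsilon_n$. For $z\ge n^{-2}$ we have $\log z\ge z-1-C(\log n)(z-1)^2$. So the log-likelihood ratio is at least $-Ln\epsilon_n^2$.

**(A3), second part.** Take $N=\lceil L_1n\epsilon_n^2\rceil$, with $L_1$ a large power of $\log n$. Consider the sieve
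$$\Big\{\sum_{j>N}\pi_j\le n^{-2},\ \max_{j\le N}|x_j|\le n^C\Big\}.$$
The variable $-\log\sum_{j>N}\pi_j$ is gamma with shape $N$ and rate $a$. With (1.1), this shows that the complement of the sieve has prior probability at most $e^{-N}$. By (5.1), the sieve has Hellinger $\epsilon_n$-entropy at most $CN\log n$.

By [10, Section 7], entropy at most $n\epsilon^2$ at radius $\epsilon$ yields tests of $p_0$ against $\{d_H>M\epsilon\}$ with both errors at most $e^{-cM^2n\epsilon^2}$, for large $M$. Take $\epsilon=L\epsilon_n$ and use the first part of (A3) to bound the denominator in Bayes' formula. This gives the second part.

**(A4).** The first part follows from (5.1). For the second, $\phi_h*(G-G_0)=K_h*(p_G-p_0)$ gives
$$d_{BL}(G,G_0)\le Ch+Ch^{-\beta}\|p_G-p_0\|_1.$$
Take $h$ to be a small negative power of $n$.

### 5.3 Decomposing Hölder functions

Now let $f_0\asymp w$, $h_j=2^{-j}$ and $s\in(1/2,s_0]$. Suppose $\|g\|_{C^s}\le B$, and put $u=gp_0$. By (5.1),
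$$|u|\le CBw,\qquad|u(y+z)-u(y)|\le CBw(y)|z|^se^{c_0|z|}.$$
Define $u_0=u$ and $u_j=u-\phi_{\sqrt3h_j}*u$ for $j\ge1$. Then $|u_j|\le CBh_j^sw$. Put
$$q_j=\frac{K_{h_j}*u_j}{f_0},\qquad\text{so that}\qquad A_0q_j=\frac{\phi_{h_j}*u_j}{p_0}.$$
By (5.1), condition (1.3) holds with constant $CB$. By (2.6), $g=\sum_jA_0q_j$, and the sum over $j\le J$ equals $S_Jg:=\phi_{h_J}*(gp_0)/p_0$.

For admissible $g$ and $J<J_n$, Lemma 12 therefore gives w.h.p.
$$|\Delta(g-S_Jg)|\le BLh_J^{s-1/2}.\tag{5.3}$$
If also $\|g\|_\infty\le Bh_J^s$, we may start the decomposition at level $J$, with $u_J=u$. This gives, for $J\le J_n$,
$$|\Delta g|\le BLh_J^{s-1/2}.\tag{5.4}$$

### 5.4 Conclusion

**Proof of (a).** By Lemma 7 it suffices to treat $\sqrt n(F-\mathbb F_n)(t)=\Delta g_t$ for $|t|\le R$. Take $h_J\asymp n^{-c'}$ with $c'>0$ small, and put $r_t=g_t-S_Jg_t$. The regularity of $p_0$ gives
$$|r_t(y)|\le Ce^{-|y-t|/h_J}+Ch_J^{s_0},\qquad\text{so}\qquad\|r_t\|_{L^2(P_0)}\le Ch_J^{1/2}.$$

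The function $g=\int_{-R}^R\operatorname{sign}((P-P_0)r_t)\,g_t\,dt$ is admissible, 1-Lipschitz and bounded by $2R$. It satisfies $(P-P_0)(g-S_Jg)=\int_{-R}^R|(P-P_0)r_t|\,dt$. Hence
$$\int_{-R}^R|\Delta r_t|\,dt\le|\Delta(g-S_Jg)|+2\sqrt n\int_{-R}^R|(\mathbb P_n-P_0)r_t|\,dt.$$
The first term is $o_P(1)$ by (5.3). The second has mean at most $CRh_J^{1/2}$.

Next, $S_Jg_t=A_0q_t$, where $q_t=K_{h_J}*(g_tp_0)/f_0$ is bounded by $Ch_J^{-\beta}$. Let $b_{n,t}$ be the function that Lemma 13 assigns to $q_t$. For small $c'$ we have $|b_{n,t}|\le n^{1/5}$ and
$$\int_{-R}^R|\Delta(S_Jg_t)-T(b_{n,t})|\,dt=o_P(1),\qquad\mathbf E\int_{-R}^Re_n\le CR\big(n^{-c}h_J^{-\beta}+h_J^{1/2}\big)\to0.$$
Lemma 6 proves (a).

**Proof of (b).** For $j\le J_n$ and $h=h_j/2$, apply (5.4) at level $j$ to
$$g=\phi_h*\operatorname{sign}\big(\phi_h*(p_G-p_0)\big),\qquad B=Ch^{-s}.$$
This gives $|\Delta g|\le Lh^{-1/2}$. Also
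$$E_0\|\phi_h*(\mathbb P_n-P_0)\|_1\le n^{-1/2}\int(\phi_h^2*p_0)^{1/2}\le C(nh)^{-1/2}.$$
So, with probability tending to one, $\|\phi_h*(p_G-p_0)\|_1\le L(nh)^{-1/2}$ for all these $h$. Convolving with $K_{\sqrt3h}$ yields
$$D_j:=\|\phi_{h_j}*(G-G_0)\|_1\le Ln^{-1/2}h_j^{-\beta-1/2}.$$

By Lemma 7 and the tails of $G_0$, for large enough $R$ it suffices to test $G-G_0$ against 1-Lipschitz functions bounded by $R$. Then (2.6) gives
$$W_1(G,G_0)\le RD_0+C\sum_{j=1}^{J_n}h_jD_j+Ch_{J_n}+o_P(n^{-1}).\tag{5.5}$$
Since $\beta>1/2$, the right side is at most $Ln^{-1/(2\beta+1)}$.

**Proof of (c).** The $j$th Littlewood–Paley piece of $\psi$ is uniformly $O(2^{-jr})$. By (1.4) and the Carlson–Beurling inequality, dividing its Fourier transform by $\overline{\hat k}$ multiplies its supremum norm by at most $C2^{j\beta}$. The sum $g$ of the resulting pieces lies in $C^s$ for some $s>1/2$, and $\int gk_x=\psi(x)$. Thus $G\psi=Pg$, and Theorem 2 applies by Section 5.3.

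**Proof of (d).** Let $k(u)=e^{-|u|}/2$ and let $G_0$ be light-tailed. We prove the first part of (A3) directly.

On $\Omega_n$ we have $p_0(Y_i)\ge e^{-L}$. Choose an integer $R'$ of polylogarithmic size so that $G_0(|x|>R')\le n^{-2}\min_ip_0(Y_i)$. Let $m=\lceil n^{1/5}\rceil$. Cut each unit interval $I_0$ of $[-R',R']$ into $O(m)$ points and open intervals $I$, with $|I|\le1/m$ and $G_0(I)\le G_0(I_0)/m$.

On each $I$, replace $G_0$ by at most three atoms with the same integrals of $1$, $e^x$ and $e^{-x}$. This leaves the mixture density unchanged outside $I$. On $I$ it changes the density by at most $C|I|G_0(I)\le Cm^{-2}p_0$.

The new density is thus $p_0(1+v)$, with $P_0v=0$ and $|v|\le Cm^{-2}$. By Chebyshev's inequality, its log-likelihood ratio is at least $-Cn^{1/5}$ with probability tending to one. Now discard the mass outside $[-R',R']$, renormalize, and perturb the atoms and weights by $e^{-L}$, for a large enough $L$. This changes the log-likelihood by $o(1)$. By (2.3), such perturbations have prior probability at least $e^{-Lm}$. The first part of (A3) follows.

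The second part follows as in Section 5.2. Then (5.1) gives $D_j\le Lh_j^{-2}n^{-2/5}$, and (5.5) gives the rate $Ln^{-1/5}$.

Finally, let $f_0\le Ce^{-|x|}$, so that (A1)–(A4) hold. Put $g=\psi-\psi''$. The function $gp_0$ is compactly supported and lies in $C^s$ for some $s\in(1/2,1)$. Differences of smooth mollifiers of small support give $gp_0=\sum_jv_j$, with $\|v_j\|_\infty\le C2^{-js}$ and $\|v_j''\|_\infty\le C2^{j(2-s)}$. All $v_j$ are supported in one compact set on which $f_0$ and $p_0$ are bounded below. The functions $q_j=(v_j-v_j'')/f_0$ satisfy $A_0q_j=v_j/p_0$ and (1.3). Theorem 2 applies. ∎

## 6. Proof of Theorem 4

With probability tending to one, $|Y_i|\le\log n$ and $p_0(Y_i)\ge n^{-2}$ for all $i$. Match $\lceil\log n\rceil$ moments of $G_0$ by a discrete measure on $\mathcal X$, and perturb it as in Step 1 of Section 3. This gives $\int\prod_i(p_G/p_0)(Y_i)\,d\Pi\ge e^{-L}$. So Lemma 8 applies with $\epsilon_n=n^{-1/2}$.

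Let $H_j$ be the monic Hermite polynomials, so that $PH_j=Gx^j$. Put $D=\lceil\sqrt{\log n}\rceil$. For $j\le2D$ we have $|H_j|\le n^{o(1)}$ on $\{|y|\le\log n\}$, and the complement of this set contributes at most $1/n$ to $PH_j$. Apply Lemma 8 to $\mathbb P_n-P$ and Chebyshev's inequality to $\mathbb P_n-P_0$. After shrinking $\Omega_n$, w.h.p.
$$|(G-G_0)x^j|\le n^{-1/3}\qquad(j\le2D).\tag{6.1}$$

The Hermite recurrence shows that $\mu_j=P_0(gH_j)$ satisfies $|\mu_j|\le C^{j+1}$. The matrix $(G_0x^{i+j})_{i,j\le D}$ has smallest eigenvalue at least $C^{-D}$. To see this, expand in Legendre polynomials on the interval where $G_0$ dominates Lebesgue measure. Hence there is a polynomial $b$ of degree at most $D$, with coefficients bounded by $C^D=n^{o(1)}$, such that $G_0(bx^j)=\mu_j$ for $j\le D$.

By Cauchy–Schwarz and Parseval,
$$\|v\|_1^2\le\int\frac{v^2}{\phi_1}=\sum_j\frac1{j!}\Big(\int vH_j\Big)^2.$$
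For $v=p_GA_Gb-gp_0$ we have $\int vH_j=G(bx^j)-\mu_j$. In absolute value this is at most $C^Dn^{-1/3}$ for $j\le D$, by (6.1), and at most $C^{D+j}$ for $j>D$. Since $D!=n^{o(1)}$, we get $\|v\|_1\le C^D(D!)^{-1/2}$. The same bound holds for $\|p_G-p_0\|_1$.

Put $f=A_Gb-g1_{|y|\le\log n}$. This function is admissible and bounded by $C^D$. The bounds just proved give, w.h.p.,
$$Pf^2\le C^D(D!)^{-1/2}\le e^{-2D}.$$
As $e^{-D}$ decays faster than any power of $1/\log n$, Lemma 8 gives $\Delta f=o_P(1)$ and $\mathbf E\|f\|_n^2\to0$. Hence
$$\sqrt n\,(G\psi-\mathbb P_ng)=\Delta g=T(b)+o_P(1),$$
and Lemma 5 finishes the proof. ∎
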